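\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[utf8]{inputenc}

\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\sub}{\subseteq}
\newcommand{\co}{\mathfrak c}
\newcommand{\cantor}{2^{\NN}}
\newcommand{\baire}{\NN^{\NN}}
\newcommand{\covM}{\operatorname{cov}(\mathcal M)}
\newcommand{\Dtwo}{\boldsymbol{\Delta}^1_2}
\newcommand{\Stwo}{\boldsymbol{\Sigma}^1_2}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Universally measurable sets without the Baire property]
{On universally measurable sets without the Baire property}
\author{Claude}
\date{Autonomous unpublished manuscript}

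\begin{abstract}
We prove in ZFC that there is a universally measurable set of reals without
the Baire property, which answers a question of Mauldin and Grzegorek. We also
prove in ZFC that there is a Lebesgue non-measurable set with the Baire
property in the restricted sense. Both statements are classical consequences
of the Continuum Hypothesis.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The Lusin and Sierpi\'nski sets, constructed under the Continuum Hypothesis
(CH), are the source of many results in Sierpi\'nski's monograph
\textit{Hypoth\`ese du continu} \cite{Si}. In particular, they witness the
following two statements (cf.\ \cite{mi-1}):

\begin{enumerate}
\item[(U)] There is a universally measurable set $A\sub\RR$ without the Baire
property.

\item[(B)] There is a Lebesgue non-measurable set $B\sub\RR$ with the Baire
property in the restricted sense.
\end{enumerate}

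Here a subset of a Polish space is {\sl universally measurable} if it is
measurable with respect to the completion of each finite Borel measure. It has
the {\sl Baire property in the restricted sense} if its trace on each closed
set has the Baire property relative to that set.

For any consequence of CH one may ask how much of CH it really needs. Pol and
Zakrzewski \cite{p-z-1}, \cite{p-z-2} examined from this point of view
Sierpi\'nski's statements $C_8$ and $C_9$, on uniform continuity and uniform
convergence. Both require a {\sl $K$-Lusin set} \cite{ba-ha}, an uncountable
subset of $\baire$ whose intersections with compact sets are countable, and
already their versions for sets of size $\aleph_1$ are equivalent to
$\mathfrak b=\aleph_1$. Behind $K$-Lusin sets stands an argument of Banach and
Kuratowski \cite{ba-ku}: a finite measure on $\baire$ is concentrated on a
$\sigma$-compact set, so a $K$-Lusin set is {\sl universally null}, i.e., null
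for all non-atomic Borel measures. We shall see that a variant of this
argument gives (U) with no additional axioms.

The question whether (U) can consistently fail is attributed to Mauldin and
Grzegorek in Miller's list of problems \cite{mi-2}; see also
\cite[Problem CG]{fr-p}, \cite{l-n-s} and \cite{l-s}. As far as we know, it
has remained open. Statement (U) holds if there is a non-meager universally
null set (see \cite{go} for a recent construction, in the Miller model). It
also holds if there is a non-meager universally measurable filter on $\NN$,
which is the case when a medial limit exists, e.g., under $\covM=\co$
(cf.\ \cite[538S]{fr}). Neither example is available in ZFC. In the random
real model all universally null sets have size at most $\aleph_1$ and are
meager (cf.\ \cite{mi-1}), and Larson \cite{la} derived from the Filter
Dichotomy that all universally measurable filters are meager. Moreover, it is
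consistent that there are only $\co$ universally measurable sets (Larson,
Neeman and Shelah \cite{l-n-s}), and even that all of them are $\Dtwo$ (Larson
and Shelah \cite{l-s}).

Small sets cannot give (B) in ZFC either, since in a model of Corazza
\cite{cor} all perfectly meager sets are Lebesgue null. We know of no earlier
ZFC proof of (B); for a recent use of Sierpi\'nski sets in this role see
\cite[Example 4.9]{e-p}.

\medskip

Following \cite{l-s}, we call a subset $B$ of a Polish space $X$
{\sl universally categorical} if $\varphi^{-1}(B)$ has the Baire property for
each continuous map $\varphi$ from a Polish space into $X$. Such a set has the
Baire property in the restricted sense. A function is universally measurable
(universally categorical) if so are the preimages of all Borel sets.

We shall establish the following in ZFC:

\begin{itemize}
\item statement (U) is true (Corollary \ref{U}), and there is even a
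universally measurable function $f:\RR\to\RR$ mapping each non-meager Borel
set onto $\RR$ (Theorem \ref{onto});

\item statement (B) is true (Corollary \ref{B}), and there is even a
universally categorical function $g:\RR\to\RR$ mapping each Borel set of
positive Lebesgue measure onto $\RR$ (Theorem \ref{onto}).
\end{itemize}

The main result is Theorem \ref{partition}: the real line can be partitioned
into meager sets in such a way that the union of {\sl any} collection of the
pieces is universally measurable. The proof combines two known facts about
$\covM$, the least number of meager sets covering $\RR$. One is
Bartoszy\'nski's description of this cardinal by eventually different
functions. The other is the measurability of unions of fewer than $\covM$
closed sets. The link between them is Proposition \ref{catch}, which shows
that $\covM$ meager sets are enough to carry all finite Borel measures.

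\medskip

Section \ref{sec:2} contains the proof of (U), and Section \ref{sec:3} the
proof of (B), which is more elementary. In Section \ref{sec:4} we pass from
sets to functions and obtain ZFC counterparts of $C_8$ and $C_9$ (the relation
between $C_8$ and $C_9$ themselves is not addressed here). In Section
\ref{sec:5} we comment on other Polish spaces and on the descriptive
complexity of the examples.

\medskip

By a {\sl measure} we mean a finite Borel measure, identified with its
completion; the only exception is the Lebesgue measure. We write
$\PP=\RR\setminus\QQ$ and identify $\PP$ with $\baire$ by a fixed
homeomorphism. A set $A\sub\RR$ is {\sl invariant} if $A+\QQ=A$. The
{\sl layers} of a transfinite sequence of sets $(M_\alpha)_{\alpha<\kappa}$
are the sets $M_\alpha\setminus\bigcup_{\beta<\alpha}M_\beta$. The universally
measurable sets and the universally categorical sets form $\sigma$-algebras
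containing the Borel sets. Both classes are stable under preimages by Borel
maps between Polish spaces: in the first case one takes image measures, and in
the second one uses the continuity of a Borel map on a dense $G_\delta$-set
(cf.\ \cite[8.38]{ke}).

\section{Partitions into meager sets and statement (U)}\label{sec:2}

\begin{theorem}\label{partition}
There is a partition $\mathcal L$ of $\RR$ into $\covM$ invariant, meager,
universally measurable sets such that each measure on $\RR$ is concentrated on
the union of countably many members of $\mathcal L$.

Consequently, the union of every subfamily of $\mathcal L$ is universally
measurable.
\end{theorem}

We need some preparation. Let us consider the following property of a family
$F\sub\baire$:
\begin{enumerate}
\item[$(*)$] for every $g\in\baire$ there is $f\in F$ such that
$f(i)\neq g(i)$ for all but finitely many $i$.
\end{enumerate}
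By a theorem of Bartoszy\'nski \cite{ba} (see \cite[Theorem 2.4.1]{b-j} or
\cite[Theorem 5.9]{bla}), the least cardinality of a family with property
$(*)$ is $\covM$.

Let $I_0,I_1,\ldots$ be a partition of $\NN$ into consecutive intervals with
$|I_n|=2^n$. For $f\in\baire$ we put
\begin{gather*}
N_f=\{x\in\baire:\ x|I_n\neq f|I_n\ \text{for all but finitely many}\ n\},\\
M_f=(N_f\cup\QQ)+\QQ,
\end{gather*}
where in the second formula $N_f$ is regarded as a subset of $\PP$.

\begin{proposition}\label{catch}
Each $M_f$ is an invariant meager $F_\sigma$-set in $\RR$. If $F\sub\baire$
has property $(*)$, then for every measure $\mu$ on $\RR$ there is $f\in F$
with $\mu(\RR\setminus M_f)=0$.
\end{proposition}

\begin{proof}
The set $N_f$ is the union over $k\in\NN$ of the sets
$$
\{x\in\baire:\ x|I_n\neq f|I_n\ \text{for all}\ n\geq k\},
$$
which are closed and nowhere dense in $\PP$. Their closures in $\RR$ are
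nowhere dense and contain no new irrational points. Hence $N_f\cup\QQ$ is a
meager $F_\sigma$-set in $\RR$, and the first assertion follows.

Now let $\mu$ be a measure on $\RR$. We may assume that $\mu(\RR)\leq 1$. For
$s\in\NN^{I_n}$ let $[s]=\{x\in\baire:\ x|I_n=s\}$, and let
\begin{enumerate}
\item[(1)] $S_n=\{s\in\NN^{I_n}:\ \mu([s])>2^{-n}\}$.
\end{enumerate}
For a fixed $n$ the sets $[s]$ are pairwise disjoint, so $|S_n|<2^n=|I_n|$. We
can therefore assign distinct numbers $i_s\in I_n$ to the elements $s$ of
$S_n$, and choose $g\in\baire$ such that
\begin{enumerate}
\item[(2)] $g(i_s)=s(i_s)$ for all $n\in\NN$ and $s\in S_n$.
\end{enumerate}
Using $(*)$, let us pick $f\in F$ which agrees with $g$ at finitely many
points only. If $f|I_n\in S_n$, then by (2) the functions $f$ and $g$ agree at
some point of $I_n$. This happens for finitely many $n$, so by (1),
\begin{enumerate}
\item[(3)] $\mu([f|I_n])\leq 2^{-n}$ for all but finitely many $n$.
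\end{enumerate}
The set $\PP\setminus N_f$ consists of the points which belong to $[f|I_n]$
for infinitely many $n$. By (3) and the Borel--Cantelli lemma it is
$\mu$-null. Since $\RR\setminus M_f\sub\PP\setminus N_f$, we are done.
\end{proof}

The passage from $S_n$ to $g$ above is the usual way of replacing slaloms by
single functions, cf.\ \cite[Section 2.4]{b-j}. The next lemma is known
(cf.\ \cite{b-s}, \cite[Section 2.6]{b-j}). We include its short proof.

\begin{lemma}\label{closed}
Let $\mathcal F$ be a family of fewer than $\covM$ $F_\sigma$-sets in $\RR$
and let $\mu$ be a measure on $\RR$. Then there is a countable family
$\mathcal F_0\sub\mathcal F$ such that
$\bigcup\mathcal F\setminus\bigcup\mathcal F_0$ is $\mu$-null. In particular,
$\bigcup\mathcal F$ is universally measurable.
\end{lemma}

\begin{proof}
Let us choose a countable family $\mathcal F_0\sub\mathcal F$ whose union $C$
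has the largest possible measure, and let $\nu(D)=\mu(D\setminus C)$ for Borel
sets $D$. Then $\nu$ vanishes on each member of $\mathcal F$, and it is enough
to show that $\bigcup\mathcal F$ is $\nu$-null. Since $\covM$ is uncountable,
$\bigcup\mathcal F$ is the union of a family $\mathcal K$ of fewer than
$\covM$ compact $\nu$-null sets.

Fix $\varepsilon>0$. Let $\mathcal V_n$ be the collection of all sets $V$ with
$\nu(V)<\varepsilon 2^{-n-1}$ which are finite unions of open intervals with
rational endpoints. Each $\mathcal V_n$ is countably infinite. Giving it the
discrete topology, we obtain a copy $Z=\prod_n\mathcal V_n$ of $\baire$. By
compactness and the outer regularity of $\nu$, each $K\in\mathcal K$ lies in
some member of $\mathcal V_n$, for every $n$. Hence the open set
$$
\{z\in Z:\ K\sub z(n)\ \text{for some}\ n\}
$$
is dense in $Z$. As $|\mathcal K|<\covM$, these sets have a common point $z$.
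Then $\bigcup\mathcal K\sub\bigcup_n z(n)$ and
$\nu(\bigcup_n z(n))<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
Let $\kappa=\covM$ and let $\{f_\alpha:\ \alpha<\kappa\}$ be a family with
property $(*)$. For $\alpha<\kappa$ we set
$$
M_\alpha=M_{f_\alpha},\qquad U_\alpha=\bigcup_{\beta<\alpha}M_\beta,\qquad
L_\alpha=M_\alpha\setminus U_\alpha .
$$
The layers $L_\alpha$ are pairwise disjoint, invariant and meager. They cover
$\RR$, by Proposition \ref{catch} applied to the Dirac measures. By Lemma
\ref{closed}, the sets $U_\alpha$ are universally measurable, and hence so are
the sets $L_\alpha$. Let $\mathcal L$ consist of the non-empty layers. Being a
cover of $\RR$ by meager sets, $\mathcal L$ has exactly $\kappa$ members.

Let $\mu$ be a measure on $\RR$. Only countably many layers have positive
measure; let $D$ be their union. We claim that
\begin{enumerate}
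\item[(1)] $\mu(U_\alpha\setminus D)=0$ for every $\alpha<\kappa$.
\end{enumerate}
We argue by induction, the case $\alpha=0$ being trivial. At a successor step
we have $U_{\alpha+1}=U_\alpha\cup L_\alpha$, where $L_\alpha$ is either
$\mu$-null or contained in $D$. If $\alpha$ is a limit ordinal, then by Lemma
\ref{closed} the set $U_\alpha$ is covered by a $\mu$-null set and countably
many sets $M_\beta$ with $\beta<\alpha$. For each of them,
$M_\beta\sub U_{\beta+1}$ and $\beta+1<\alpha$, so $M_\beta\setminus D$ is
$\mu$-null by the inductive hypothesis. This proves (1).

By Proposition \ref{catch}, $\mu$ is concentrated on a single set $M_\alpha$,
hence on $U_{\alpha+1}$. Now (1) gives $\mu(\RR\setminus D)=0$.

Finally, if $A$ is a union of layers, then $A\cap D$ is a countable union of
$\mu$-measurable sets and $A\setminus D$ is $\mu$-null. Thus $A$ is
$\mu$-measurable.
\end{proof}

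To deduce (U) we could now quote the theorem on non-measurable unions from
\cite{bu}, \cite{four}. For invariant sets, however, Ulam's argument against
two-valued measures on $\RR$ gives more.

\begin{lemma}\label{split}
Let $\mathcal I$ be the $\sigma$-ideal of meager sets or the $\sigma$-ideal of
Lebesgue null sets in $\RR$. Let $\mathcal L\sub\mathcal I$ be a disjoint
family of invariant sets with $\bigcup\mathcal L\notin\mathcal I$. Then there
is a subfamily of $\mathcal L$ whose union $A$ has the property that both $A$
and $\RR\setminus A$ meet every Borel set not in $\mathcal I$.
\end{lemma}

\begin{proof}
Since $|\mathcal L|\leq\co$, we can label the sets $L\in\mathcal L$ with
distinct points $t_L\in\cantor$. For $n\in\NN$ and $i\in\{0,1\}$ let
$$
A_{n,i}=\bigcup\{L\in\mathcal L:\ t_L(n)=i\}.
$$
Suppose that for every $n$ there is $i(n)$ with $A_{n,i(n)}\in\mathcal I$. At
most one $L\in\mathcal L$ satisfies $t_L(n)\neq i(n)$ for all $n$, and all the
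other members of $\mathcal L$ lie in $\bigcup_n A_{n,i(n)}$. This would give
$\bigcup\mathcal L\in\mathcal I$. So there is $n$ for which neither $A_{n,0}$
nor $A_{n,1}$ is in $\mathcal I$.

If $D\notin\mathcal I$ is a Borel set, then the complement of $D+\QQ$ is in
$\mathcal I$, by the zero-one law. Hence $D+\QQ$ meets each of the sets
$A_{n,0}$, $A_{n,1}$, and by their invariance so does $D$. These two sets are
disjoint, so $A=A_{n,0}$ is as required.
\end{proof}

Theorem \ref{partition} and Lemma \ref{split} together give (U) in the
following form.

\begin{cor}\label{U}
There is an invariant universally measurable set $A\sub\RR$ such that both $A$
and $\RR\setminus A$ meet every non-meager Borel set. In particular, $A$ does
not have the Baire property.
\end{cor}

\section{Increasing sequences of $G_\delta$-sets and statement (B)}
\label{sec:3}

Increasing $\omega_1$-sequences of $G_\delta$-sets are a classical tool for
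constructing perfectly meager sets, by picking one point from each layer
(cf.\ \cite{mi-1}). We shall keep whole layers instead, and allow sequences of
any length.

\begin{theorem}\label{chain}
Let $(H_\alpha)_{\alpha<\lambda}$ be an increasing transfinite sequence of
$G_\delta$-sets in a Polish space $X$. Then the union of any collection of
layers of this sequence is universally categorical.
\end{theorem}

\begin{proof}
A continuous preimage of such a sequence is again an increasing sequence of
$G_\delta$-sets, and its layers are the preimages of the original ones. So it
suffices to show that every union $B$ of layers has the Baire property in $X$.

Let us note first that
\begin{enumerate}
\item[(1)] the union of an increasing transfinite sequence
$(E_\beta)_{\beta<\alpha}$ of nowhere dense sets in $X$ is meager.
\end{enumerate}
This is clear if $\alpha$ has a countable cofinal subset. Otherwise, a
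countable dense subset of the union lies in a single $E_\beta$, and then the
union is even nowhere dense.

Next, we shall verify that
\begin{enumerate}
\item[(2)] every non-empty open set $W\sub X$ contains a non-empty open set
$V$ in which $B$ is either meager or comeager.
\end{enumerate}
If all the sets $H_\alpha\cap W$ are nowhere dense, then $B\cap W$ is meager
by (1), and we take $V=W$. Otherwise, let $\alpha$ be the least ordinal such
that $H_\alpha$ is dense in some non-empty open set $V\sub W$. Being a
$G_\delta$-set, $H_\alpha$ is comeager in $V$, while
$V\cap\bigcup_{\beta<\alpha}H_\beta$ is meager by (1). Hence the layer
$H_\alpha\setminus\bigcup_{\beta<\alpha}H_\beta$ is comeager in $V$. This
layer is either contained in $B$ or disjoint from $B$, and (2) follows.

A maximal disjoint family of sets $V$ as in (2) is countable and has dense
union. Therefore $B$ has the Baire property.
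\end{proof}

\begin{cor}\label{B}
There is an invariant universally categorical set $B\sub\RR$ such that both
$B$ and $\RR\setminus B$ meet every Borel set of positive Lebesgue measure. In
particular, $B$ has the Baire property in the restricted sense and is not
Lebesgue measurable.
\end{cor}

\begin{proof}
Every invariant Lebesgue null set $E$ lies in an invariant null
$G_\delta$-set: if $H\supseteq E$ is a null $G_\delta$-set, then
$\bigcap_{q\in\QQ}(H+q)$ will do.

We define invariant null $G_\delta$-sets $H_\alpha$ by transfinite recursion.
As long as $U_\alpha=\bigcup_{\beta<\alpha}H_\beta$ is null, we pick
$x\notin U_\alpha$ and let $H_\alpha$ be an invariant null $G_\delta$-set
containing $U_\alpha\cup(x+\QQ)$. The sequence is strictly increasing, so the
recursion stops at some ordinal $\lambda$, where $U_\lambda$ is not null.

The layers of $(H_\alpha)_{\alpha<\lambda}$ are pairwise disjoint invariant
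null sets with union $U_\lambda$. Lemma \ref{split} provides a union $B$ of
layers such that $B$ and its complement meet all Borel sets of positive
measure. By Theorem \ref{chain}, $B$ is universally categorical.
\end{proof}

\section{Functions, uniform continuity and uniform convergence}\label{sec:4}

By taking countable products we can replace the two complementary sets in
Corollaries \ref{U} and \ref{B} by continuum many disjoint ones.

\begin{theorem}\label{onto}\hfill\null
\begin{enumerate}
\item There is a universally measurable function $f:\RR\to\RR$ such that
$f(D)=\RR$ for every non-meager Borel set $D$.

\item There is a universally categorical function $g:\RR\to\RR$ such that
$g(D)=\RR$ for every Borel set $D$ of positive Lebesgue measure.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $A_0$ be the set given by Corollary \ref{U} in case (1), and by Corollary
\ref{B} in case (2), and let $A_1=\RR\setminus A_0$. We define
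$\Phi:\RR^\NN\to\cantor$ by letting $\Phi(x)(n)=i$ whenever $x(n)\in A_i$. The
preimage under $\Phi$ of a subbasic clopen set is the preimage of $A_0$ or
$A_1$ under a projection. Hence $\Phi$ is universally measurable in case (1)
and universally categorical in case (2). Its fibers are the products
$$
\Phi^{-1}(t)=\prod_{n\in\NN}A_{t(n)},\qquad t\in\cantor .
$$
Let us fix a Borel bijection $e:\cantor\to\RR$.

\smallskip

(1). The sets $A_0$ and $A_1$ meet all non-meager Borel sets, so they are
dense Baire subspaces of $\RR$. By a theorem of Oxtoby \cite{ox}, a countable
product of second countable Baire spaces is a Baire space. Thus each fiber of
$\Phi$ is a dense Baire subspace of $\RR^\NN$, and so it meets every
non-meager Borel set in $\RR^\NN$.

Let $h:\RR\to\RR^\NN$ be constant on $\QQ$ and map $\PP$ homeomorphically onto
the dense $G_\delta$-set $\PP^\NN$. If $D\sub\RR$ is a non-meager Borel set,
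then $h(D\cap\PP)$ is a non-meager Borel set in $\RR^\NN$, and it meets all
fibers of $\Phi$. Since $h$ is Borel, $f=e\circ\Phi\circ h$ is as required.

\smallskip

(2). Let $\gamma$ be a probability measure on $\RR$ with the same null sets as
the Lebesgue measure. Both $A_0$ and $A_1$ have outer $\gamma$-measure $1$. A
product of sets of full outer measure has full outer measure for the product
measure (see \cite[254L]{fr}), so each fiber of $\Phi$ meets every Borel set
of positive $\gamma^\NN$-measure. By the isomorphism theorem for non-atomic
probability measures (see \cite[17.41]{ke}), there is a Borel isomorphism
$h:\RR\to\RR^\NN$ carrying $\gamma$ to $\gamma^\NN$. We let
$g=e\circ\Phi\circ h$.
\end{proof}

In particular, the fibers of $f$ partition $\RR$ into $\co$ universally
measurable sets, each of them non-meager in every interval. The fibers of $g$
partition $\RR$ into $\co$ universally categorical sets of full outer Lebesgue
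measure.

Let us recall that $C_8$ provides a continuous function on a set of $\co$
reals with no uniformly continuous restriction to an uncountable set, and
$C_9$ provides a pointwise convergent sequence of functions on such a set with
no uncountable set of uniform convergence. The following ZFC counterparts show
that universal measurability has no effect on continuity in the sense of
category, and that the restricted Baire property has no effect on uniform
convergence in the sense of measure.

\begin{cor}\label{counterparts}\hfill\null
\begin{enumerate}
\item There is a universally measurable function $f:\RR\to\RR$ whose
restriction to any non-meager set with the Baire property is discontinuous.

\item There is a sequence of universally categorical functions
$g_n:\RR\to\RR$ which converges to zero pointwise, but does not converge
uniformly on any measurable set of positive Lebesgue measure.
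\end{enumerate}
\end{cor}

\begin{proof}
Let $f$ and $g$ be as in Theorem \ref{onto}. A non-meager set with the Baire
property contains a Borel set $D$ which is a comeager subset of an open
interval. Each non-empty relatively open subset of $D$ is mapped by $f$ onto
$\RR$, so $f|D$ has no points of continuity. This gives (1). For (2) we take
$g_n=g/(n+1)$ and note that $g$ is unbounded on each measurable set of
positive measure.
\end{proof}

\begin{remark}
Corollary \ref{counterparts} cannot be extended in ZFC to arbitrary non-meager
or non-null sets. Shelah \cite{sh} proved it consistent that every real
function is continuous on some non-meager set. By a result of Weiss (see
\cite{pinc}), it is consistent that every pointwise convergent sequence of
real functions converges uniformly on some set of positive outer measure.
\end{remark}

\section{Comments}\label{sec:5}

\subsection{Other Polish spaces}
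The choice of the real line is inessential.

\begin{proposition}
In every uncountable Polish space $X$, neither of the following classes
contains the other: the universally measurable sets, and the sets with the
Baire property in the restricted sense.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be as in Corollaries \ref{U} and \ref{B}, and let
$j:\PP\to X$ be a homeomorphic embedding. Then $j(\PP)$ is a $G_\delta$-set in
$X$, dense in its closure $Y$. The set $j(A\cap\PP)$ is universally measurable
and does not have the Baire property in $Y$. On the other hand, the image of
$B$ under a Borel isomorphism of $\RR$ onto $X$ is universally categorical and
not universally measurable.
\end{proof}

\subsection{The complexity of the examples}
It is consistent that all $\Dtwo$-sets have the Baire property and are
Lebesgue measurable. However, whenever there is an irregular $\Dtwo$-set at
all, our examples can be found in this class.

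\begin{theorem}\label{definable}\hfill\null
\begin{enumerate}
\item If some $\Dtwo$-set of reals lacks the Baire property, then some
universally measurable $\Dtwo$-set of reals lacks the Baire property.

\item If some $\Dtwo$-set of reals is not Lebesgue measurable, then some
universally categorical $\Dtwo$-set of reals is not Lebesgue measurable.
\end{enumerate}
\end{theorem}

\begin{proof}
We shall use the theorem of Ihoda and Shelah \cite{i-s}: all $\Dtwo$-sets have
the Baire property (are Lebesgue measurable) if and only if for each real $a$
there is a Cohen (random) real over $L[a]$.

\smallskip

(1). Let $a$ be a real with no Cohen real over $L[a]$. If $g$ is infinitely
often equal to each element of $\baire\cap L[a]$, and $g'$ is infinitely often
equal to each element of $\baire\cap L[a,g]$, then $L[a,g,g']$ contains a
Cohen real over $L[a]$ (this is shown in the proof of Bartoszy\'nski's
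theorem, cf.\ \cite[Section 2.4]{b-j}). Hence there is a real $b$ such that
$F=\baire\cap L[b]$ has property $(*)$. In particular, $F$ is uncountable, and
the canonical well-ordering of $L[b]$ lists it in type $\omega_1$.

Let us repeat the proof of Theorem \ref{partition} with this list. The layers
are the fibers of the function $\rho:\RR\to\baire$ which assigns to $x$ the
first $f\in F$ with $x\in M_f$. The relation $x\in M_f$ is Borel in $(x,f)$
and the well-ordering is $\Stwo$-good, so the graph of $\rho$ is $\Stwo$.
Since $\rho$ is defined everywhere, the preimages of clopen sets are $\Dtwo$.
In the proof of Lemma \ref{split}, let us label the layer $\rho^{-1}(f)$ with
the characteristic function of the graph of $f$, identifying $\NN\times\NN$
with $\NN$. The resulting set $A$ is then the preimage under $\rho$ of a
clopen set.

\smallskip

(2). Let $a$ be a real with no random real over $L[a]$. Let
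$(H_\alpha)_{\alpha<\omega_1}$ list the null $G_\delta$-sets coded in $L[a]$,
following the canonical well-ordering of their codes. These sets cover $\RR$,
so there are uncountably many codes and $\omega_1^{L[a]}=\omega_1$. The layers
of the sequence $(H_\alpha+\QQ)_{\alpha<\omega_1}$ partition $\RR$ into
invariant Borel null sets.

Let $\varphi:Z\to\RR$ be a continuous map on a Polish space and let $D$ be a
countable dense set in $Z$. Then
$\varphi(D)\sub\bigcup_{\alpha<\delta}H_\alpha$ for some $\delta<\omega_1$.
The sequence of codes of these sets belongs to $L[a]$ and is countable there,
so their union lies in a single $H_\beta$. The $G_\delta$-set
$\varphi^{-1}(H_\beta)$ is dense in $Z$, and $H_\beta$ is covered by countably
many layers. Hence the preimage of any union of layers is Borel up to a meager
set. Thus all unions of layers are universally categorical, and we finish as
in (1), letting $\rho(x)$ be the code of the first $H_\alpha$ with
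$x\in H_\alpha+\QQ$.
\end{proof}

\subsection{Closed copies of the irrationals}
Assuming $\mathfrak d=\co$, Pol and Zakrzewski \cite{p-z-1} constructed a set
of irrationals which meets every closed copy of the irrationals and has fewer
than $\co$ points in each compact set. We do not know if ZFC proves that there
is a universally measurable set $A\sub\baire$ such that both $A$ and its
complement meet every closed copy of the irrationals in $\baire$. Such a set
could not have the Baire property. The proof of Theorem \ref{partition} does
not seem to adapt to this setting: it takes $\mathfrak d$ $\sigma$-compact
subsets of $\baire$ to carry all measures, whereas Lemma \ref{closed} applies
only to fewer than $\covM$ sets.

\end{document}
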